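\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Helmholtz's free jet as the inviscid limit of steady Navier-Stokes flows through a slit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the discontinuous flow of Helmholtz and Kirchhoff from the Navier-Stokes equations. A viscous fluid passes between two large open reservoirs through a slit in a thin, perfectly slipping wall. We prove that symmetric steady flows exist for every viscosity, and that all of them converge to Helmholtz's free jet when the viscosity tends to zero and then the reservoirs grow. The flow separates at the edges, the vorticity concentrates on the free streamlines, and Torricelli's law holds with the contraction coefficient $\pi/(\pi+2)$. No smallness or uniform bound is assumed on the solutions.
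\end{abstract}

\tableofcontents

\section{Introduction}

We study plane steady flows $\bu=[u,v]$ of an incompressible fluid with viscosity $\nu>0$,
\begin{equation}\label{ns}
\bu\cdot\nabla \bu+\nabla \mathrm{p}=\nu\Delta \bu,\qquad \Div \bu=0,
\end{equation}
through the opening $|y|<1$ in the wall $\{x=0,\ |y|\ge1\}$. \emph{Our question is which ideal flow is selected as $\nu\to0$.}

There are two classical candidates. One is the potential flow, which turns around the edges and loses no pressure. The other is the discontinuous flow of Helmholtz \cite{He} and Kirchhoff \cite{Ki}. Here the fluid leaves the edges as a jet of unknown shape, separated from fluid at rest by two vortex sheets. If the flux through the upper half of the opening is $1$, the speed on the sheets is
\[
q_H=\frac{\pi+2}{\pi},
\]
and the jet contracts to the fraction $1/q_H\approx0.611$ of the opening. We write $\bu_H$ for this flow; it is given explicitly in Section \ref{sec-H}.

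Free streamline flows have an extensive theory as solutions of the Euler equations \cite{BZ,Gi,AC,ACF}. Their relation to viscous flow is much less clear. In Prandtl's picture each sheet is the limit of a thin shear layer. Such a layer drags the adjacent fluid along, and Batchelor \cite{Ba} proposed that behind a bluff body it produces rotating eddies in place of dead water. Guo and Nguyen \cite{GN}, who justified Prandtl's expansion over a moving plate, name wakes, jets and shear layers among the flows that the theory should describe. For a separated flow, however, the first task is to find the outer flow and the position of the layer. \emph{We carry out this task for the slit, and for all symmetric solutions at once.}

\subsection{Boundary conditions}

We consider flows that are symmetric about $y=0$, and work in the upper half-plane. For $R\ge10$ let
\[
D=\big((-R,R)\times(0,R)\big)\setminus S,\qquad S=\{0\}\times[1,R],\qquad E=(0,1).
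\]
The boundary consists of the wall $S$, the axis $T=[-R,R]\times\{0\}$, and the other three sides $O$ of the rectangle. In $\overline D$ the two faces of $S$ are distinguished; they meet at the edge $E$. We call $F=\{0^-\}\times[1,R]$ the front face and $\{0^+\}\times(1,R]$ the back face.

Write $u=\psi_y$, $v=-\psi_x$ and $\omega=v_x-u_y$. Then \eqref{ns} becomes
\begin{equation}\label{vort}
-\Delta\psi=\omega,\qquad \bu\cdot\nabla\omega=\nu\Delta\omega .
\end{equation}
Given a flux $Q>0$, we impose
\begin{equation}\label{bc}
\psi=0\ \text{ on }T,\qquad \psi=Q\ \text{ on }S,\qquad \partial_n\psi=0\ \text{ on }O,
\end{equation}
\begin{equation}\label{bcw}
\omega=0\ \text{ on }\partial D\setminus\{E\}.
\end{equation}
On $T$ these conditions express the symmetry. On $S$ they are Navier's conditions of perfect slip: no penetration and no shear stress. Through $O$ the fluid may enter or leave, in the normal direction and without vorticity.

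A \emph{solution} is a function $\psi\in H^2(D)$ satisfying \eqref{vort}--\eqref{bcw}, with $\omega$ of class $H^1$ away from $E$. The only requirement at the edge is thus that the dissipation $\nu\int|\nabla\bu|^2$ be finite. By elliptic regularity and reflection, $\psi$ and $\omega$ are smooth in $D$ and of class $C^2$ and $C^1$, respectively, in $\overline D\setminus\{E\}$.

We normalize the Bernoulli function $\Phi=\mathrm{p}+\frac12|\bu|^2$ by $\Phi(0^+,R)=0$. The difference of head between the reservoirs, and the corresponding speed of Torricelli, are
\[
P=\Phi(-R,0),\qquad q=\sqrt{2P}.
\]
They are unknowns of the problem. We shall see that $P>0$.

\subsection{Main result and discussions}

\begin{theorem}\label{main}
Let $Q=1$. For every $\nu>0$ and $R\ge10$, the set $\mathcal S(\nu,R)$ of solutions is not empty. For every $1\le p<2$ and every compact subset $\cK$ of $\{y>0\}\setminus\{x=0,\,y\ge1\}$,
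\begin{equation}\label{limit}
\lim_{R\to\infty}\ \limsup_{\nu\to0}\ \sup_{\mathcal S(\nu,R)}\Big(|q-q_H|+\|\bu-\bu_H\|_{L^p(\cK)}\Big)=0 .
\end{equation}
Moreover, for fixed $R$, compact $\cK\subset D$ and $\gamma>0$, all solutions with small $\nu$ satisfy
\begin{equation}\label{scaling}
0<\omega\le C\nu^{-\frac12-\gamma}\ \text{ on }\cK,\qquad \nu\int_\cK\omega^2\le C\nu^{\frac12-\gamma},
\end{equation}
where $C$ depends only on $R$, $\cK$ and $\gamma$.
\end{theorem}

Rescaling gives the classical law of efflux.

\begin{corollary}
For an opening of width $\ell$, the total flux and the difference of head $P$ satisfy
\[
\text{flux}=\Big(\frac{\pi}{\pi+2}+o(1)\Big)\,\ell\,\sqrt{2P},
\]
as first the Reynolds number and then the relative size of the reservoirs tend to infinity.
\end{corollary}

\begin{remark}
\emph{The theorem concerns symmetric flows and slipping walls, and the limits are taken in the stated order. We do not treat no-slip walls, for which the vorticity need not have a sign. The bounds \eqref{scaling} are those of a layer of Prandtl's thickness $\sqrt\nu$, up to the loss $\gamma$, but we do not identify the profile inside the layer.}
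\end{remark}

In a smooth domain, Navier's conditions produce only weak boundary layers; see \cite{CMR}. Indeed, if the edge were rounded and \eqref{bcw} kept, the potential flow would be an exact solution, with $P=0$. At a sharp edge it has infinite dissipation. Viscosity therefore imposes a Kutta condition, and the edge emits vorticity. Near the edge the problem has no small parameter, so we use no approximate solution. The proof has three ingredients.

The first is that the emitted vorticity is positive (Section \ref{sec-viscous}). This leads to local $L^1$ and $L^\infty$ bounds (Section \ref{sec-vort}), which show that the last term in
\begin{equation}\label{bern}
\nabla\Phi=-\omega\nabla\psi+\nu\nabla^\perp\omega,\qquad \nabla^\perp=(-\partial_y,\partial_x),
\end{equation}
is negligible away from the front face.

The second, and the main one, is a sharp bound on the length of the level curves of $\Phi$ (Section \ref{sec-level}). If viscosity is dropped from \eqref{bern}, then for any positive increasing function $G$,
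\[
-\Div\big(G(\Phi)\nabla\psi\big)=\omega\big(G+G'|\bu|^2\big)\ \ge\ 2\sqrt{GG'}\,|\nabla\Phi| .
\]
The choice $G(s)=\sqrt{s/P}$ on $(0,P)$ gives, in the limit,
\begin{equation}\label{key}
\Delta(Q-\psi)_+\ \ge\ q\,|D\Theta| ,
\end{equation}
where $\Theta$ equals $1$ in the jet and $0$ on the back face. This is one half of Helmholtz's free boundary condition: the speed on the boundary of the jet is at least $q$. It requires no regularity of that boundary and no information on possible eddies.

The third ingredient supplies the other half (Section \ref{sec-proof}). By \eqref{key} and comparison, the jet lies inside Helmholtz's jet with the same flux and head. It is therefore at least as fast on the axis. The balance of vertical momentum gives the opposite inequality after integration along the axis. Equality follows, and it rules out all eddies at once.

Let us comment on earlier work. After \cite{GN}, steady Prandtl expansions were justified at a wall at rest \cite{GM,GI,GZ}, globally in $x$ \cite{IM}, and for closed streamlines in a disk \cite{FGLT}. These papers construct a solution near a given ansatz, with a smooth Euler flow and a layer attached to the boundary. Gui, Xie and Xu \cite{GXX} classify the classical Euler flows that are strong local limits of steady viscous flows in bounded domains and periodic strips; they leave open weaker limits such as vortex sheets. We know of no earlier derivation of a free streamline flow from the Navier-Stokes equations.

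Several of our tools are borrowed. The Bernoulli function and its level sets are central in \cite{GW,Am,KPR}. The symmetrization in Lemma \ref{lem-L1} is that of Delort and Schochet \cite{De,Sc}. The use of the arithmetic-geometric mean inequality above is modelled on the Modica-Mortola bound \cite{Mo}. Inequality \eqref{key} is a one-sided version of the weak formulation of Alt and Caffarelli \cite{AC}, and the comparison of free boundaries goes back to Lavrentiev, Gilbarg and Serrin; see \cite{Gi}.

\medskip
\textbf{Notation.} We write $z=(x,y)$, $n$ for the outer normal and $\cH^1$ for length. Polar coordinates about $E$ are $(r,\theta)$, with $\theta\in(0,2\pi)$ measured from $S$. The distance from $z$ to $F$ along paths in $D$ is $d(z)$, and $N_\eps=\{d\le\eps\}$. Thus $N_\eps$ is the union of the disk of radius $\eps$ about $E$ and the strip $[-\eps,0^-]\times[1,R]$. In Sections \ref{sec-viscous}--\ref{sec-level}, constants may depend on $R$ and on fixed compact sets, but not on $\nu$ unless this is indicated.

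\section{Construction of the viscous flows}\label{sec-viscous}

Let $\psi_0\in H^1(D)$ be the harmonic function satisfying \eqref{bc} with $Q=1$. In this section we prove the following.

\begin{proposition}\label{prop-visc}
A solution exists for all $\nu,Q>0$ and $R\ge10$. Every solution has these properties.
\begin{itemize}
\item[(a)] $\omega>0$ and $\psi\ge Q\psi_0$ in $D$, and $\|\psi\|_{L^1}\lesssim Q$.
\item[(b)] For $0<r<1$, $\displaystyle\int_0^{2\pi}(\psi-Q)(r,\theta)\sin\tfrac\theta2\,d\theta\le0$.
\item[(c)] Along $\partial D\setminus\{E\}$, traversed with $D$ on the left, $\Phi$ is strictly decreasing, with nonzero derivative except at the corners. In particular $P>0$.
\item[(d)] $\displaystyle\int_{-R}^Ru(x,0)^2\,dx\le q^2R$, and $q\ge cQ/\sqrt R$ with an absolute constant $c>0$.
\end{itemize}
\end{proposition}

\subsection{The edge}

For $f\in L^2(D)$, let $\cG f\in H^1(D)$ solve $-\Delta\cG f=f$ and \eqref{bc} with $Q=0$. We use three standard facts on the Laplacian near the tip of a crack; see \cite{Gr}. The right-angled corners of $D$ are removed by reflection.
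\begin{itemize}
\item[(E1)] We have $\psi_0=1-c_0r^{1/2}\sin\frac\theta2+O(r)$ with $c_0>0$. There is a positive harmonic function $K=r^{-1/2}\sin\frac\theta2+O(r^{1/2})$ satisfying \eqref{bc} with $Q=0$. The function $Q\psi_0+\cG f$ lies in $H^2(D)$ if and only if
\begin{equation}\label{kutta}
\int_DKf=\pi c_0Q,
\end{equation}
and then its $H^2$ norm is $\lesssim Q+\|f\|_{L^2}$.
\item[(E2)] The harmonic functions in $L^2(D)$ that vanish on $\partial D\setminus\{E\}$ are the multiples of a positive function $K_0=r^{-1/2}\sin\frac\theta2+O(r^{1/2})$.
\item[(E3)] $\Delta:W^{1,p}_0(D)\to W^{-1,p}(D)$ is an isomorphism for $\frac43<p<4$.
\end{itemize}
The first two come from expansion in $\sin(j\theta/2)$. For the third, opening the crack by a square root $\xi$ produces the weight $|\xi|^{2-p}$, which is a Muckenhoupt $A_p$ weight exactly in this range.

\subsection{Properties of solutions}

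\begin{proof}[Proof of (a)]
Since $\psi\in H^2$, we have $\bu\in L^p$ for all finite $p$, and $\psi-Q=O(r^{3/4})$. Solve $\nu\Delta\omega_1=\Div(\bu\omega)$ in $W^{1,3/2}_0$. By (E2),
\begin{equation}\label{decomp}
\omega=kK_0+\omega_1
\end{equation}
for some constant $k$. Hence $\omega\in L^p$ for $p<4$, and (E3) gives $\omega_1\in W^{1,3}_0$. So $\omega_1$ is continuous and vanishes at $E$.

If $k\le0$, the maximum principle gives $\omega\le0$ and $\psi\le Q\psi_0$. By (E1) this contradicts $\psi-Q=O(r^{3/4})$. Thus $k>0$, $\omega>0$ and $\psi\ge Q\psi_0$. Hopf's lemma gives $\cG1\lesssim K$, so $\int\cG\omega=\int\omega\,\cG1\lesssim Q$ by \eqref{kutta}.
\end{proof}

\begin{proof}[Proof of (b)]
Write the integral as $r^{1/2}j(r)$. Then $j(0^+)=0$ and
\[
r^{-3/2}(r^2j')'=-\int_0^{2\pi}\omega\sin\tfrac\theta2\,d\theta\le0 .
\]
If $r^2j'$ were positive somewhere, then $j(0^+)=-\infty$. So $j'\le0$ and $j\le0$.
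\end{proof}

\begin{proof}[Proof of (c) and (d)]
By \eqref{bern} and \eqref{bcw}, the tangential derivative of $\Phi$ is $\nu\partial_n\omega$, which is negative by Hopf's lemma. This proves (c). In particular, $\Phi\le P$ on $T$, while $\Phi(x,R)\ge P$ for $x<0$ and $\Phi(x,R)\ge0$ for $x>0$.

The second component of \eqref{bern} reads
\[
\Phi_y=\partial_x(\psi_x\psi_y)+\tfrac12\partial_y(\psi_y^2-\psi_x^2)+\nu\omega_x .
\]
By \eqref{decomp} and \eqref{bern}, all the differentiated functions belong to $W^{1,1}(D)$. We integrate over $D$. Since $\psi_x\psi_y$ and $\omega$ vanish on the vertical parts of the boundary,
\[
\frac12\int_Tu^2+\frac12\int_{y=R}v^2=\int_T\Phi-\int_{y=R}\Phi\le 2PR-PR .
\]
This is the first claim in (d). Finally, $\psi_0$ dominates the harmonic measure of $\{0\}\times[1,2]$ in $(-2,2)\times(0,2)$. So $u(x,0)\ge cQ$ for $|x|\le1$, which gives the second claim.
\end{proof}

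\subsection{Existence}

Let $X\subset L^2(D)$ be the affine hyperplane \eqref{kutta}. For $f\in X$, let $\bu\in H^1$ be the velocity of $Q\psi_0+\cG f$. For $\tau\in[0,1]$, the Lax-Milgram lemma gives a unique $\varpi\in K_0+H^1_0$ with
\[
\nu\Delta\varpi=\tau\Div(\bu\varpi).
\]
As in the proof of (a), $\varpi>0$. Let $M_\tau f$ be the multiple of $\varpi$ that lies in $X$. Since $\varpi\in L^2$ depends continuously on $\tau\bu\in L^8$, the map $(\tau,f)\mapsto M_\tau f$ is continuous and compact. The map $M_0$ is constant, and fixed points of $M_1$ are solutions. By the Leray-Schauder theorem, it suffices to bound the fixed points $\omega=M_\tau\omega$ in $L^2$.

We multiply the equation for $\omega$ by $Q-\psi$. The edge contributes nothing, because $\omega\in L^3$, $\psi-Q=O(r^{3/4})$ and $\bu\in L^8$. Since $\psi\ge0$, we get
\[
\int_D\omega^2=\int_{\partial D}(Q-\psi)|\partial_n\omega|\le Q\int_{T\cup O}|\partial_n\omega| .
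\]
Next we multiply by a smooth $\zeta\ge0$ that equals $1$ on $T\cup O$ and vanishes near $E$:
\[
\int_{T\cup O}|\partial_n\omega|\le\int_D\omega\big(\tau\nu^{-1}\bu\cdot\nabla\zeta+\Delta\zeta\big)\le C_\nu\|\omega\|_{L^2}\big(1+\|\bu\|_{L^2}\big).
\]
As in (a), $\|\psi\|_{L^1}\lesssim Q$. By the Gagliardo-Nirenberg inequality, $\|\bu\|_{L^2}\lesssim\|\psi\|_{L^1}^{1/3}\|\psi\|_{H^2}^{2/3}$. Therefore $\|\omega\|_{L^2}^2\le C_{\nu,Q}(1+\|\omega\|_{L^2}^{5/3})$. This is the required bound, and Proposition \ref{prop-visc} is proved.

\section{Vorticity estimates}\label{sec-vort}

The estimates of this section hold up to every part of the boundary except the front face.

\begin{proposition}\label{prop-vort}
Let $\cK\subset\overline D\setminus F$ be compact and let $\gamma>0$. Every solution with $Q,q,\nu\le1$ satisfies
\begin{equation}\label{vort-est}
\int_\cK\omega\lesssim1,\qquad \sup_\cK\omega+\nu\int_\cK|\nabla\omega|^2\le C_\gamma\nu^{-\frac12-\gamma},
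\end{equation}
and
\begin{equation}\label{error}
\nu\int_\cK|\nabla\omega|\,(1+|\bu|)\lesssim\nu^{1/10}.
\end{equation}
\end{proposition}

\subsection{$L^1$ estimates}

\begin{lemma}\label{lem-L1}
Under the assumptions of Proposition \ref{prop-vort}, $\int_\cK\omega\lesssim1$.
\end{lemma}

\begin{proof}
Green's formula and Proposition \ref{prop-visc}(d) give
\[
\int_D(1-\psi_0)\,\omega=\int_T\partial_y\cG\omega\le\int_Tu\lesssim1 .
\]
This is the claim away from $S$. It remains to treat the back face.

Fix $1<y_1<y_0<2$, and set $\eta=(y-y_0)_+$ and $\chi=\eta^4$. We multiply the vorticity equation by $\int_0^y\chi$ and integrate over $D\cap\{x>0\}$. Since $\partial_n\omega\le0$, we obtain $\int\chi\omega\psi_x\le\nu\int\chi'\omega$. Extend $\psi,\omega,\eta,\chi$ evenly across $y=R$, and let $B=(0,R)\times(y_1,2R-y_1)$. Then
\begin{equation}\label{back}
\int_B\chi\,\omega\,\psi_x\le4\int_B\eta^3\omega,\qquad \int_Bx\,\omega\lesssim1 .
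\end{equation}
The second bound follows from \eqref{kutta}, since $K\gtrsim x$ on $B\cap D$.

Let $g$ be the Green function of the half-plane $x>0$. With $\varrho_\pm^2=(x\pm x')^2+(y-y')^2$,
\[
\partial_xg(z,z')=\frac{x'\big((y-y')^2+x'^2-x^2\big)}{\pi\varrho_+^2\varrho_-^2}
=\frac{x'}{\pi\varrho_+^2}+\frac{2xx'(x'-x)}{\pi\varrho_+^2\varrho_-^2}.
\]
Let $\omega^*$ be the mirror image across $x=R$ of $\omega\mathbf 1_{B\cap\{x>R/2\}}$. After even reflection of $\psi$ across $x=R$, the difference between $\psi-Q$ and the $g$-potential of $\omega\mathbf 1_B+\omega^*$ is harmonic in $(0,\frac32R)\times(y_1,2R-y_1)$. It vanishes on $x=0$ and is bounded in $L^1$. Hence its gradient is bounded on $B\cap\supp\chi$. The potential of $\omega^*$ increases with $x$ in $B$, because $\partial_xg\ge0$ for $x'\ge x$. Symmetrizing the remaining term, we get
\[
\int_B\chi\omega\psi_x\ge\frac12\iint_{B\times B}J\,\omega(z)\omega(z')-C\int_B\chi\omega,
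\]
where
\[
J=\frac{\chi(y)x'+\chi(y')x}{\pi\varrho_+^2}+\frac{2xx'(x'-x)\big(\chi(y)-\chi(y')\big)}{\pi\varrho_+^2\varrho_-^2}.
\]
Suppose that $\eta(y)\ge\eta(y')$. The last term is at most $4\eta(y)^3xx'/(\pi\varrho_+^2)$ in absolute value. Also $4\eta^3x\le\frac12\chi+Cx^4$ and $x\le\varrho_+$. By symmetry, it follows in all cases that
\[
J\ge\min\{\chi(y),\chi(y')\}\,\frac{x+x'}{2\pi\varrho_+^2}-Cxx' .
\]
Now $(x+x')/(\pi\varrho_+^2)$ is the $L^2(\mathbb R)$ inner product of the Poisson kernels of the half-plane at $z$ and $z'$. Each of them has mass at least $c$ on $(-R,3R)$. By the Cauchy-Schwarz inequality, the quadratic form with this kernel, evaluated on a positive measure on $B$, dominates the square of its mass.

Let $m(t)$ be the integral of $\omega$ over $B\cap\{\chi>t\}$. Combining these bounds with \eqref{back} gives
\[
\int_0^{R^4}m(t)^2\,dt\lesssim1+\int_B(\chi+\eta^3)\,\omega\lesssim1+\int_0^{R^4}m(t)\,(1+t^{-1/4})\,dt .
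\]
Thus $\int m^2\lesssim1$. Since $m$ is nonincreasing and $y_0\in(1,2)$ is arbitrary, the lemma follows.
\end{proof}

\subsection{$L^\infty$ estimates and proof of Proposition \ref{prop-vort}}

Fix $z_0\in\overline D\setminus F$. Let $B_a$ be the ball of radius $a$ about $z_0$ for the distance in $D$, and let $C_a$ be the circular part of its boundary. Choose $a_0<1$ so that $B_{2a_0}$ is a disk, a half-disk or a quarter-disk whose closure does not meet $F$. Odd and even reflections and the $L^1$ bound on $\psi$ give
\begin{equation}\label{BS}
|\bu(z)|\lesssim1+\int_{B_{2a_0}}\frac{\omega(z')}{|z-z'|}\,dz',\qquad z\in B_{a_0}.
\end{equation}
Set $M(a)=2+\sup_{B_a}\omega$. Take $a_0/2\le a<a'\le a_0$, and write $\delta=(a'-a)/4$ and $M'=M(a')$.

For $t\in(a+\delta,a'-\delta)$, \eqref{BS} and Lemma \ref{lem-L1} yield
\[
\sup_{C_t}|\bu|\lesssim\frac1\delta+\int_{B_{a'}}\frac{\omega(z')\,dz'}{\big||z'-z_0|-t\big|+1/M'} .
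\]
The integral of the right side in $t$ is $\lesssim\log M'$. Hence $\sup_{C_t}|\bu|\lesssim\delta^{-1}\log M'$ for a set of such $t$ of measure $\delta$. Let $\zeta$ be the radial Lipschitz cutoff that decreases from $1$ to $0$ with slope $-1/\delta$ on exactly these circles. Testing the vorticity equation with $\zeta^2\omega$ gives
\begin{equation}\label{cacc}
\nu\int_{B_{a+\delta}}|\nabla\omega|^2\lesssim\int\omega^2\big(|\bu||\nabla\zeta|+\nu|\nabla\zeta|^2\big)\lesssim\delta^{-2}M'\log M' .
\end{equation}

By the maximum principle, $\sup_{B_a}\omega\le\sup_{C_t}\omega$ for $t\in(a,a+\delta)$. On each of these arcs,
\[
\sup_{C_t}\omega^3\lesssim\Big(\int_{C_t}\omega\Big)^3+\int_{C_t}\omega\int_{C_t}|\nabla\omega|^2 .
\]
We choose $t$ so that both integrals are at most three times their averages. This gives
\[
M(a)^3\lesssim\delta^{-4}\nu^{-1}M'\log M' .
\]
By Young's inequality, $M(a)\le\frac12M(a')+C_\gamma\delta^{-N}\nu^{-1/2-\gamma}$ for some $N=N(\gamma)$. The usual iteration over radii \cite[Ch.~V, Lemma 3.1]{Gq} gives $M(a_0/2)\le C_\gamma\nu^{-1/2-\gamma}$. A covering argument and \eqref{cacc} now prove \eqref{vort-est}.

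Finally, \eqref{BS} and \eqref{vort-est} give $\|\bu\|_{L^1(\cK)}\lesssim1$ and $\|\bu\|_{L^\infty(\cK)}\lesssim\nu^{-1/4-\gamma}$. Therefore $\|\bu\|_{L^2(\cK)}\lesssim\nu^{-1/8-\gamma}$, while $\nu\|\nabla\omega\|_{L^2(\cK)}\lesssim\nu^{1/4-\gamma}$. Taking $\gamma$ small proves \eqref{error}. \qed

\section{Level curves of the Bernoulli function}\label{sec-level}

We now let $\nu\to0$ with $R$ fixed.

\begin{proposition}\label{prop-limit}
Consider solutions with $Q=1$ and $\nu\to0$. Along a subsequence, the speeds converge to a number $q\in(0,\infty)$, and the stream functions converge to a superharmonic function $\psi\ge\psi_0$ in $W^{1,p}_{\rm loc}(\overline D\setminus F)$ for all $p<2$. Let $w=(1-\psi)_+$. There is a function $\Theta:D\to[0,1]$, locally of bounded variation, such that:
\begin{itemize}
\item[(i)] $\Theta=1$ almost everywhere on $\{w>0\}$.
\item[(ii)] $q|D\Theta|\le\Delta w$ as measures in $D$. Away from $F\cup T$, this remains true across $O$ if $w,\Theta$ are extended evenly, and across the back face if they are extended by zero.
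\item[(iii)] $q\sqrt{1-\kappa^2}\,|D\Theta|\le-\kappa\Delta\psi+(1-\kappa)\Delta w$ in $D$, for all $\kappa\in(0,1)$.
\item[(iv)] $w$ does not vanish identically on $\{\frac18<d<\frac34\}$.
\end{itemize}
\end{proposition}

We do not yet know that the speeds are bounded. So we divide $\psi$ and $\nu$ by $\max\{1,q\}$, and assume throughout this section that
\[
\max\{Q,q\}=1,\qquad \nu\to0 .
\]
By Proposition \ref{prop-visc}(d), $P$ stays away from zero. By \eqref{error} and a diagonal argument, we can choose $\eps\to0$ along the sequence so that
\begin{equation}\label{eps}
\nu\int_{D\setminus N_\eps}|\nabla\omega|\,(1+|\bu|)\le\eps .
\end{equation}

\subsection{The curves are almost streamlines}

By Proposition \ref{prop-visc}(c), for each $s\in(0,P)$ there is exactly one point $z_s\in\partial D\setminus\{E\}$ with $\Phi(z_s)=s$. It lies on $T$ or on $O\cap\{x>0\}$, so $d(z_s)\ge1$. Call $s$ \emph{regular} if $z_s$ is not a corner and $s$ is not a critical value of $\Phi$ in $D$. Almost every $s$ is regular.

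For regular $s$, the level curve starting at $z_s$ has no other endpoint, so it must approach $E$. Let $\Gamma_s$ be its part from $z_s$ to the first point in $N_\eps$. This arc cuts $D\setminus N_\eps$ in two. Let $A_s$ be the part adjacent to $x=-R$; the other part is adjacent to the back face. The outer normal of $A_s$ on $\Gamma_s$ is $-\nabla\Phi/|\nabla\Phi|$. The arcs are disjoint and their starting points are ordered, so $\Gamma_{s'}$ runs inside $A_s$ for $s'>s$.

By the coarea formula, \eqref{bern} and \eqref{eps},
\[
\int_0^P\osc_{\Gamma_s}\psi\,ds\le\int_{D\setminus N_\eps}|\bu\cdot\nabla\Phi|\le\eps .
\]
Let $I$ be the set of regular $s$ for which this oscillation is at most $\sqrt\eps$. Then $|I|\ge P-\sqrt\eps$.

We have no uniform estimates inside $N_\eps$. Nevertheless, the Kutta condition identifies the value of $\psi$ on the curves.

\begin{lemma}\label{lem-level}
Suppose that $Q$ stays away from zero. For small $\eps$ and all $s\in I$,
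\[
|\psi-Q|\le C\sqrt\eps\ \text{ on }\Gamma_s,\qquad \psi\ge Q-C\sqrt\eps\ \text{ in }D\setminus A_s .
\]
\end{lemma}

\begin{proof}
In $N_\eps$ we have $\psi\ge Q\psi_0\ge Q-C\sqrt\eps$. Since $\Gamma_s$ ends there, $\psi\ge Q-\delta$ on $\Gamma_s\cup N_\eps$, with $\delta=C\sqrt\eps$. In particular $z_s\in O$.

We prolong $\Gamma_s$ to the front face by a path $\Gamma'\subset N_\eps$. It follows $\partial N_\eps$ until it reaches the set $\{x=-\eps,\ y\ge1+\eps\}$, and then runs horizontally to $F$. Then $\dist(E,\Gamma')\ge\dist(E,\Gamma_s)/\sqrt2$. Let $Z$ be the component of $D\setminus(\Gamma_s\cup\Gamma')$ adjacent to the back face. The function $\psi$ is superharmonic and satisfies the Neumann condition on $O$. So $\psi\ge Q-\delta$ in $Z$, which proves the lower bounds.

For the upper bound, suppose that $\sigma=\min_{\Gamma_s}\psi-Q$ is positive. Let $H$ be the bounded harmonic function in $D\setminus\Gamma_s$ that equals $1$ on $\Gamma_s$ and $0$ on $\partial D$. The minimum principle gives $\psi-Q\psi_0\ge\sigma H$ in $D$. Hence $\psi-Q-\sigma H\ge-\delta$ on $\Gamma'$. The same bound holds on $\Gamma_s$ and on $\partial Z\cap\partial D$, and therefore throughout $Z$.

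Let $r=\frac12\min\{1,\dist(E,\Gamma_s)\}$. The slit circle of radius $r$ about $E$ lies in $Z$, so Proposition \ref{prop-visc}(b) gives
\begin{equation}\label{sigma}
\sigma\int_0^{2\pi}H(r,\theta)\sin\tfrac\theta2\,d\theta\le4\delta .
\end{equation}
We claim that this integral is bounded below. Fix a conformal map of $D$ onto the unit disk; near $E$ it behaves like a square root. The image of $z_r=(0,1-r)$ is at distance comparable to $\sqrt r$ both from the unit circle and from the image of $E$. The image of $\Gamma_s$ has diameter at least $c$, and it comes within $C\sqrt r$ of the image of $E$. So its diameter is still bounded below after the automorphism that moves the image of $z_r$ to $0$. A continuum in the closed unit disk has harmonic measure at $0$ at least a constant times its diameter \cite{FRW}. Thus $H(z_r)\ge c$, and Harnack's inequality proves the claim.

Now \eqref{sigma} gives $\sigma\lesssim\sqrt\eps$. Since $s\in I$, the upper bound follows.
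\end{proof}

\subsection{The length estimate}

Fix $\kappa\in(0,1)$ and set
\[
G(s)=\sqrt{\kappa^2+(1-\kappa^2)s/P},\qquad\text{so that}\qquad 2\sqrt{GG'}=\frac{q\sqrt{1-\kappa^2}}{P}.
\]
For a fixed smooth $\zeta\ge0$ on $\overline D$ that vanishes near $F\cup T$, define
\[
\ell(\zeta)=\frac1P\int_I\int_{\Gamma_s}\zeta\,d\cH^1ds,\qquad \Lambda=\int_IG'(s)\mathbf 1_{A_s}\,ds .
\]
Note that $0\le\Lambda\le1-\kappa$.

\begin{lemma}\label{lem-length}
Let $\beta:\mathbb R\to[0,1]$ be smooth and nonincreasing, with $\beta(\psi)=1$ on $\Gamma_s$ for all $s\in I$. Then, along the sequence,
\begin{equation}\label{length}
(1-o(1))\,q\sqrt{1-\kappa^2}\;\ell(\zeta)\le\kappa\int_D\zeta\omega+\int_D\Lambda\,\beta(\psi)\,\nabla\zeta\cdot\nabla\psi+o(1).
\end{equation}
\end{lemma}

\begin{proof}
For small $\eps$, $\zeta$ vanishes on $N_\eps$. We integrate $\Div(\zeta\beta(\psi)\nabla\psi)$ over $A_s$. Only $\Gamma_s$ contributes a boundary term. Since $\beta'\le0$,
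\begin{equation}\label{div}
\int_{A_s}\zeta\beta(\psi)\,\omega+\int_{\Gamma_s}\zeta\,\partial_n\psi\le\int_{A_s}\beta(\psi)\nabla\zeta\cdot\nabla\psi .
\end{equation}
The coarea formula bounds the first term from below, and \eqref{bern} the second:
\[
\int_{A_s}\zeta\beta(\psi)\,\omega\ge\int_{I\cap(s,P)}\int_{\Gamma_{s'}}\frac{\zeta\omega}{|\nabla\Phi|}\,ds',
\qquad
\partial_n\psi\ge\frac{\omega|\bu|^2-\nu|\nabla\omega||\bu|}{|\nabla\Phi|}.
\]
We multiply \eqref{div} by $G'(s)$, integrate over $I$, and add the inequality
\[
\kappa\int_I\int_{\Gamma_s}\frac{\zeta\omega}{|\nabla\Phi|}\,ds\le\kappa\int_D\zeta\omega .
\]
The term containing $\nu$ is $O(\eps)$, by the coarea formula and \eqref{eps}. We obtain
\[
\int_I\int_{\Gamma_s}\frac{\zeta\,\omega\,\big(\widetilde G(s)+G'(s)|\bu|^2\big)}{|\nabla\Phi|}\,ds
\le\kappa\int_D\zeta\omega+\int_D\Lambda\beta(\psi)\nabla\zeta\cdot\nabla\psi+O(\eps),
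\]
where $\widetilde G(s)=\kappa+\int_{I\cap(0,s)}G'\ge(1-o(1))G(s)$, uniformly in $s$. Finally,
\[
\omega\big(G+G'|\bu|^2\big)\ge2\sqrt{GG'}\,\omega|\bu|\ge\frac{q\sqrt{1-\kappa^2}}{P}\big(|\nabla\Phi|-\nu|\nabla\omega|\big).
\]
One more use of \eqref{eps} gives \eqref{length}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-limit}}

The functions $\psi$ and $\Delta\psi$ are bounded in $L^1$ on compact subsets of $\overline D\setminus F$. We pass to a subsequence along which $Q\to\bar Q$, $q\to\bar q>0$, and $\psi\to\bar\psi$ almost everywhere and in $W^{1,p}_{\rm loc}(\overline D\setminus F)$ for $p<2$.

Choose $\zeta_0\ge0$ supported in $\{\frac18<d<\frac34\}$ and equal to $1$ on $\{\frac14\le d\le\frac12\}$. Every $\Gamma_s$ crosses the latter set, so
\begin{equation}\label{cross}
\liminf\ell(\zeta_0)\ge\tfrac14 .
\end{equation}
If $\bar Q=0$, then $\bar\psi=0$ by Proposition \ref{prop-visc}(a). Lemma \ref{lem-length} with $\beta\equiv1$ then gives $\bar q\sqrt{1-\kappa^2}\le C\kappa$, which is false for small $\kappa$. Hence $\bar Q>0$. In the original normalization, this says that the speeds have a finite limit.

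Let $\bar w=(\bar Q-\bar\psi)_+$. For $\tau>0$, take $\beta=1$ on $(-\infty,\bar Q+\tau]$ and $\beta=0$ on $[\bar Q+2\tau,\infty)$. Lemma \ref{lem-level} shows that $\beta$ is admissible for small $\eps$, and that $\Lambda\to1-\kappa$ almost everywhere on $\{\bar w>0\}$. The upper limit of the last integral in \eqref{length} is therefore at most
\[
-(1-\kappa)\int_D\nabla\zeta\cdot\nabla\bar w+\int_{\{\bar Q\le\bar\psi\le\bar Q+2\tau\}}|\nabla\zeta||\nabla\bar\psi| .
\]
The second term tends to zero with $\tau$, since $\nabla\bar\psi=0$ almost everywhere on $\{\bar\psi=\bar Q\}$. Thus
\begin{equation}\label{final}
\bar q\sqrt{1-\kappa^2}\,\limsup\ell(\zeta)\le\kappa\limsup\int_D\zeta\omega-(1-\kappa)\int_D\nabla\zeta\cdot\nabla\bar w .
\end{equation}

The functions $P^{-1}\int_I\mathbf 1_{A_s}\,ds$ have total variation, weighted by $\zeta$, at most $\ell(\zeta)$. Their even extension across $O$ and their extension by zero across the back face create no further variation. Let $\Theta$ be the $L^1$ limit of a subsequence. Lemma \ref{lem-level} gives (i). Lower semicontinuity and \eqref{final}, for $\zeta$ compactly supported in $D$, give (iii).

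By Lemma \ref{lem-L1} we may let $\kappa\to0$ in \eqref{final}, also when $\zeta$ does not vanish on $O$ or on the back face. This gives (ii), because $\bar w\le\bar Q(1-\psi_0)$ has zero trace on $S$. Together with \eqref{cross}, it also gives (iv). Dividing $\bar\psi$, $\bar w$ and $\bar q$ by $\bar Q$ restores the original normalization. \qed

\section{Proof of the main theorem}\label{sec-proof}

Existence was shown in Proposition \ref{prop-visc}. By Proposition \ref{prop-limit}, $q$ is bounded on $\mathcal S(\nu,R)$ uniformly for small $\nu$. So \eqref{scaling} follows from Proposition \ref{prop-vort} after a bounded rescaling.

To prove \eqref{limit}, take any sequence $R\to\infty$ and, for each $R$, any limit $(q,\psi,w,\Theta)$ given by Proposition \ref{prop-limit}. It suffices to show that, along a subsequence, $q\to q_H$ and $\psi$ converges in $L^1_{\rm loc}$ to the stream function of $\bu_H$. Indeed, for superharmonic functions this implies convergence in $W^{1,p}_{\rm loc}$ for $p<2$.

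From now on, constants do not depend on $R$. Since $0\le w\le1-\psi_0$, the function $w$ is subharmonic in the whole rectangle, including across $S$. We always use its upper semicontinuous representative.

\subsection{Helmholtz's flow}\label{sec-H}

We recall the classical solution \cite{Ki,BZ}, with flux $1$ and free streamline speed $1$. Its complex velocity $V=u-iv$ ranges over the quarter-disk $|V|<1$, $0<\arg V<\frac\pi2$. The complex potential and the position are
\[
\varphi+i\Psi=\frac2\pi\log\frac{2V}{1-V^2},\qquad x+iy=\frac2\pi\Big(\log\frac{1+V}{1-V}-\frac1V\Big).
\]
Real $V$ corresponds to the axis, and imaginary $V$ to the wall $\{x=0,\ y\ge q_H\}$. The arc $V=e^{it}$ corresponds to the free streamline
\[
\Sigma:\qquad x=\frac2\pi\Big(\log\cot\frac t2-\cos t\Big),\quad y=1+\frac2\pi\sin t,\qquad 0<t<\frac\pi2 .
\]
Let $Z_H$ be the closed region in $\{x\ge0\}$ above $\Sigma$. We put $\Psi=1$ there, and $W=1-\Psi$. The boundary of $Z_H$ is $C^1$. On the side of the jet, $W$ is $C^1$ up to $\partial Z_H$, with $|\nabla W|=1$ on $\overline\Sigma$ and $|\nabla W|<1$ on the rest of the wall. The flow $\bu_H$ of Theorem \ref{main} has the stream function $\Psi(q_Hz)$.

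Let $U_H(x)=\Psi_y(x,0)$. On the axis $U_H^2\,dx=V\,d\varphi$, so the formulas give
\begin{equation}\label{H-mom}
\int_{-\infty}^XU_H^2\,dx-X=\frac2\pi\Big(\frac1{U_H(X)}-U_H(X)\Big)\longrightarrow0\qquad\text{as }X\to\infty .
\end{equation}

\subsection{A comparison principle}

\begin{lemma}\label{lem-touch}
Let $Z$ be the closure of a domain with $C^1$ boundary, and let $z_0\in\partial Z$. Suppose that, near $z_0$, the function $w\ge0$ is subharmonic, properties (i) and (ii) hold, and $\Theta=0$ almost everywhere in $Z$. Then $w(z)\to0$ as $z\to z_0$.

Suppose in addition that $w\le b$ outside $Z$ near $z_0$, where $b$ is $C^1$ up to $\partial Z$, vanishes there, and $|\nabla b(z_0)|<q$. Then $\Theta=0$ almost everywhere near $z_0$.
\end{lemma}

\begin{proof}
By (i), $w=0$ in the interior of $Z$ near $z_0$. The mean value inequality and upper semicontinuity give $w(z_0)\le\frac12w(z_0)$. This proves the first claim.

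Suppose that $z_0\in\supp w$. Since $w$ is subharmonic, it is positive on a subset of positive length of every small circle about $z_0$. On almost every such circle, $\Theta$ thus takes each of the values $0$ and $1$ on a set of positive length. Its variation on the circle is at least $2$, so $|D\Theta|(B_t(z_0))\ge2t$. By Jensen's formula and (ii), the mean of $w$ over the circle of radius $a$ is
\[
\frac1{2\pi}\int_0^a\Delta w\big(B_t(z_0)\big)\frac{dt}t\ge\frac{qa}\pi .
\]
But $w\le b$ bounds this mean by $|\nabla b(z_0)|a/\pi+o(a)$, a contradiction. So $w=0$ near $z_0$. By (ii), $\Theta$ is constant there, and hence zero.
\end{proof}

We use the lemma by \emph{sliding}. Let $\cA=\supp\Theta$. We move a set $Z$ continuously, starting from a position disjoint from $\cA$, so that possible contacts stay in a compact set. At a first contact, $\Theta=0$ almost everywhere in $Z$, and so $w$ vanishes continuously on $\partial Z$. If the maximum principle then gives $w\le b$ for a harmonic barrier as in the lemma, the contact is impossible.

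\subsection{Confinement of the jet}

\begin{lemma}\label{lem-conf}
For large $R$, we have $\cA\cap\{x>0\}\subset\{y<1+6/q\}$ and $q<400$.
\end{lemma}

\begin{proof}
We slide closed disks $Z$ of radius $a\ge2/q$ and center $z_c$. The barrier is
\[
b=\frac{\log(|z-z_c|/a)}{\log2}\qquad\text{on } a\le|z-z_c|\le2a .
\]
It equals $1\ge w$ on the outer circle, and its slope on the inner circle is less than $q$.

Extend $w$ and $\Theta$ from $D\cap\{x>0\}$ evenly across $O$, and by zero to $\{x<0,\ 1<y<2R-1\}$. Take $a=2/q$, which is at most $C\sqrt R$ by Proposition \ref{prop-visc}(d). Move the center horizontally from $x=-2a$ to $x=R$, at any height in $[1+3a,R]$. No contact occurs, which proves the first claim.

Suppose that $q\ge400$, and take $a=1/200$. The same argument shows that $\Theta=0$ on $\{x>0,\ y\ge1+3a\}$. Now consider $w,\Theta$ on all of $D$, extended evenly across $O$. Start from the center $(1,2)$, and move it through the connected set of points at distance more than $1/10$ from $S\cup T$. We find that $\Theta=0$ on this set too. The two sets cover $\{\frac18<d<\frac34\}$, which contradicts (i) and (iv).
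\end{proof}

We now replace $\psi(z)$ by $\psi(z/q)$, and likewise $w$ and $\Theta$. Properties (i)--(iii) then hold with $1$ in place of $q$. The wall begins at the height $\alpha=q<400$, and the rectangle has size $L=qR\ge c\sqrt R$. For $x>0$ the set $\cA$ lies in $\{y<Y\}$, where $Y=406$.

We also need a notion of speed on the axis. If $f\ge0$ is superharmonic in a half-disk about $(x,0)$, then
\[
\frac2{\pi t}\int_0^\pi f(x+t\cos\vartheta,\,t\sin\vartheta)\sin\vartheta\,d\vartheta
\]
is nonincreasing in $t$, by the argument for Proposition \ref{prop-visc}(b). Let $U[f](x)\in[0,\infty]$ be its limit as $t\to0$. It equals $f_y(x,0)$ if $f$ is $C^1$ and vanishes on the axis. It is monotone and additive in $f$. As a supremum of averages of $f$, it is lower semicontinuous under $L^1$ convergence. Proposition \ref{prop-visc}(d) and Fatou's lemma therefore give
\begin{equation}\label{mom}
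\int_{-L}^LU[1-w]^2\,dx\le L .
\end{equation}

\begin{lemma}\label{lem-flat}
Let $k=1/(2Y)$. For large $R$,
\begin{equation}\label{height}
\cA\cap\{x>0\}\subset\big\{y<Y,\ y\le1+Ce^{-kx}\big\},
\end{equation}
and, for $C\le X\le L$,
\begin{equation}\label{mom-loc}
\int_{-X}^XU[1-w]^2\,dx\le X+Ce^{-kX}.
\end{equation}
\end{lemma}

\begin{proof}
On $[0,L]\times[0,Y]$, for $\lambda\ge1$, consider the harmonic functions
\[
b_\lambda=\lambda-y+h(x)\frac{\sin ky}{k},\qquad h(x)=\frac65\,\frac{\cosh k(L-x)}{\cosh kL}\le\frac{12}5e^{-kx}.
\]
They are even about $x=L$. Since $ky\le\frac12$, we have $b_\lambda\ge1\ge w$ on $x=0$ and on $y=0$. Also $w=0$ on $y=Y$. Using $|h'|\le kh$ and $h\le\frac65<2\cos\frac12$, we get
\[
|\nabla b_\lambda|^2\le1-2h\cos ky+h^2<1 .
\]
For $y>0$ the gradient does not vanish, because $h'\ne0$ for $x<L$ and $h(L)<1$.

We slide the sets $Z=\{b_\lambda\le0\}$, which are empty for $\lambda>Y$, down to $\lambda=1$. It follows that $b_1>0$ on $\cA$ in this rectangle, which gives \eqref{height}. It also follows that $w\le(b_1)_+$. Hence $U[1-w]\ge1-h(x)$ for $0<x<L$. Inserting this in \eqref{mom} for $x>X$ gives \eqref{mom-loc}.
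\end{proof}

\subsection{Identification of the limit}

We let $R\to\infty$. Along a subsequence, $\alpha$ converges, $w$ converges in $L^1_{\rm loc}(\{y>0\})$, and, by (ii), $\Theta$ converges in $L^1_{\rm loc}(D_\alpha)$. Here we keep the same letters for the limits, and
\[
D_\alpha=\{y>0\}\setminus\{x=0,\ y\ge\alpha\}.
\]
The limit $w$ is subharmonic in the half-plane, with $0\le w\le1$. It vanishes on $\{x=0,\ y>\alpha\}$, since the bound $w\le C|x|$ holds uniformly near each such point. Properties (i) and (ii), with $q=1$, hold in $D_\alpha$. The conclusions \eqref{height} and \eqref{mom-loc} persist.

\medskip
\emph{Step 1: $w\le W$.} For $\lambda>1$, we slide
\[
Z_\lambda=\lambda Z_H+(\lambda-1,0),\qquad b_\lambda(z)=W\Big(\frac{z-(\lambda-1,0)}{\lambda}\Big).
\]
We have $Z_\lambda\subset\{x\ge\lambda-1,\ y>\lambda\}$. By \eqref{height}, it is disjoint from $\cA$ for $\lambda>Y$. As long as $\lambda$ stays away from $1$, contacts are confined to a compact subset of $\{x>0,\ y>0\}$. The barrier equals $1$ on the axis, and its slope on $\partial Z_\lambda$ is at most $1/\lambda<1$. The maximum principle applies in the unbounded region $\{y>0\}\setminus Z_\lambda$, because $w-b_\lambda$ is bounded. So no contact occurs, and $w\le b_\lambda$. Letting $\lambda\to1$, we get $w\le W$, and $\Theta=0$ almost everywhere in $Z_H$.

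\medskip
\emph{Step 2: $w=W$.} By Step 1, $U[1-w]\ge U_H>0$. Subtracting \eqref{H-mom} from \eqref{mom-loc} and letting $X\to\infty$ gives
\[
\int_{\mathbb R}\big(U[1-w]^2-U_H^2\big)\,dx\le0 .
\]
So $U[1-w]=U_H$ almost everywhere. The function $W-w$ is nonnegative and superharmonic in Helmholtz's jet, and $U[W-w]$ vanishes at some point of the axis. By the monotonicity in the definition of $U$, it vanishes in a half-disk, and hence in the whole jet. Thus $w=W$, and $\Theta$ is the indicator function of the jet.

\medskip
\emph{Step 3: $\alpha=q_H$.} Since $W$ vanishes on $\{x=0,\ y>\alpha\}$, we have $\alpha\ge q_H$. If $\alpha>q_H$, the segment $\{0\}\times(q_H,\alpha)$ lies in $D_\alpha$. On it, $|D\Theta|=\cH^1$, whereas $\Delta w=|\nabla W|\,\cH^1$ with $|\nabla W|<1$. This contradicts (ii). Hence the original speeds $q$ converge to $q_H$.

\medskip
\emph{Step 4: the fluid outside the jet is at rest.} The functions $\psi$ are nonnegative and superharmonic, and $\min\{\psi,1\}\to\Psi$. So a subsequence converges in $L^1_{\rm loc}(D_\alpha)$ to a superharmonic function $\psi$, which equals $\Psi$ in the jet and is at least $1$ in $Z_H$. Property (iii) passes to the limit. On $\Sigma$ we have $\Delta w=|D\Theta|=\cH^1$, so that there
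\[
-\Delta\psi\ge\frac{\sqrt{1-\kappa^2}-1+\kappa}{\kappa}\,\cH^1 .
\]
Letting $\kappa\to0$ gives $-\Delta\psi\ge\cH^1$ on $\Sigma$.

Take $z_0\in\Sigma$. By lower semicontinuity, $\psi(z_0)\le1$. Jensen's formula then bounds the mean of $\psi$ over the circle of small radius $a$ about $z_0$ by $1-a/\pi$. Suppose that $\psi\not\equiv1$ in the interior of $Z_H$. Hopf's lemma gives $\psi\ge1+c\dist(\cdot,\Sigma)$ in $Z_H$ near $z_0$, with $c>0$. The same mean is then at least $1-(1-c)a/\pi-o(a)$, a contradiction.

Therefore $\psi=\Psi$. Undoing the rescaling and using $q\to q_H$, we obtain convergence to $\Psi(q_Hz)$, the stream function of $\bu_H$. This proves \eqref{limit} and Theorem \ref{main}. \qed

\end{document}
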